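\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\integers}{\mathbb{Z}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\teich}{\mathcal{T}}
\DeclareMathOperator{\mcg}{Mod}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\stab}{Stab}

\begin{document}

\title{Geodesics with many self-intersections, and partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Dehn--Thurston coordinates to systems of closed geodesics with crossings. On any hyperbolic surface $S$ of finite area, the number of systems with given coordinates and exactly $k$ crossings turns out not to depend on the coordinates: it is the coefficient $p_S(k)$ of $q^k$ in $\prod_{n\geq1}(1-q^n)^{-3|\chi(S)|}$. It follows that long systems with $k$ crossings are asymptotically $p_S(k)$ times as numerous as simple ones.

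We then let $k$ grow. On a closed surface of genus $g$, the closed geodesics with at most $k$ self-intersections fall into $\exp\bigl((2\pi+o(1))\sqrt{(g-1)k}\bigr)$ mapping class group orbits. For filling systems we find the exact asymptotics of the number of orbits. The constant involves the volume of moduli space, because a random orbit, rescaled, converges to a Weil--Petersson random hyperbolic metric.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Notation}
Throughout, $S$ is a connected oriented surface with a complete hyperbolic metric $X$ of finite area, and $\chi=\chi(S)$. A pants decomposition of $S$ has $D$ curves and $|\chi|$ pairs of pants, and the Teichm\"uller space $\teich(S)$ has dimension $2D$. Closed geodesics are primitive and unoriented. A \emph{multicurve} is a finite sum $\gamma=\sum a_i\gamma_i$, possibly empty, of distinct closed geodesics with positive integer coefficients. The $\gamma_i$ need not be simple or disjoint. If $\gamma_i$ has $k_i$ self-intersections, the \emph{crossing number} of $\gamma$ is
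\[
\iota(\gamma)=\sum_i a_i^2k_i+\sum_{i<j}a_ia_j\,i(\gamma_i,\gamma_j).
\]
The \emph{type} of $\gamma$ is its orbit under the mapping class group $\mcg(S)$. We write $(q)_n=(1-q)\cdots(1-q^n)$ for $0\leq n\leq\infty$, and define $p_S(k)$ by
\[
\sum_{k\geq0}p_S(k)q^k=(q)_\infty^{-3|\chi|}.
\]
Thus $p_S(k)$ counts the partitions of $k$ into parts of $3|\chi|$ colors.

\medskip

How many geodesics have $k$ self-intersections? Mirzakhani \cite{mirzsimple} counted the simple ones by length. Rivin \cite{rivin} treated curves and systems of curves with one double point, using the fact that such a curve lives in a pair of pants. By later work of Mirzakhani \cite{mirzorbits} and of Erlandsson and Souto \cite{es,esbook}, every type has asymptotically $cL^{2D}$ members of length at most $L$. This leaves open the dependence on $k$, both of the constants and of the number of types. We study these two questions here.

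Our starting point is an exact formula. In Section \ref{coordsec} we define Dehn--Thurston coordinates for arbitrary multicurves. Theorem \ref{main}, proved in Sections \ref{treesec}--\ref{gluesec}, says that
\[
\boxed{\ \sum_\gamma q^{\iota(\gamma)}=\prod_{n=1}^\infty\frac1{(1-q^n)^{3|\chi|}},\ }
\]
where $\gamma$ runs over the multicurves with any given admissible coordinates. The constant term is the classical Dehn--Thurston theorem. On the thrice punctured sphere there are no coordinates, and the formula says that there are $3,9,22,51,108,\dots$ multicurves with $1,2,3,4,5,\dots$ crossings.

Let $N_k(L)$ be the number of multicurves with $k$ crossings and length at most $L$. We deduce (Theorem \ref{lengththm}) that
\[
\boxed{\ \lim_{L\to\infty}\frac{N_k(L)}{N_0(L)}=p_S(k).\ }
\]
Erlandsson and Souto \cite{es} computed this ratio for $k=1$ and $k=2$, finding $3|\chi|$ and $\frac92|\chi|(|\chi|+1)$. We know of no earlier formula for general $k$.

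Next, let $S$ be closed of genus $g$, and let $\mathcal O(k)$ be the number of types of closed geodesics with at most $k$ self-intersections. Building on work of Sapir \cite{sapirorbits}, Aougab and Souto \cite{as} placed $\log\mathcal O(k)$ between two different multiples of $\sqrt k$. We close the gap (Theorem \ref{typethm}):
\[
\boxed{\ \log\mathcal O(k)\sim2\pi\sqrt{(g-1)k}.\ }
\]
The same theorem gives the exponential growth rate of the number of closed geodesics when length and self-intersection number are bounded together, a problem studied in \cite{sapirbounds}.

For multicurves we can be much more precise. Let $T(k)$ be the number of types of filling multicurves with $k$ crossings, each weighted by the inverse of the order of its stabilizer. If $V_g$ is the Weil--Petersson volume of moduli space, then (Theorem \ref{wpthm})
\[
\boxed{\ T(k)\sim\frac{V_g}{2^{2g-3}}\left(\frac k{\pi^2(g-1)}\right)^{3g-3}p_S(k).\ }
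\]
The left hand side is purely topological. Geometry enters because almost every multicurve with many crossings, and coordinates of order $\sqrt k$, is close to a multiple of the Liouville current of a hyperbolic metric (Theorem \ref{limitthm}).

Several ideas in the proofs have antecedents. The step-by-step refinement in Section \ref{treesec} is akin to B\'edard's inductive description of cosets in Weyl groups \cite{bedard}, and to the Gessel--Reutenauer correspondence between permutations and multisets of necklaces \cite{gr}. Starr \cite{starr} showed that permutations weighted by inversions have a limit shape governed by Liouville's equation, and Section \ref{limitsec} is a surface version of this. Discrete analogues of Weil--Petersson volumes, with a parameter $q$ that weights crossings of chords, occur in physics \cite{okuyama}.

\section{Coordinates for curves with crossings}
\label{coordsec}

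We use the following facts about geodesic currents \cite{bonahon,esbook}. A current is a $\pi_1(S)$-invariant Radon measure on the unoriented geodesics of $\mathbb H^2$; multicurves are examples. Length $\ell$ and intersection number $i$ extend continuously to currents, and $i(\gamma,\gamma)=2\iota(\gamma)$. Currents of bounded length form a compact set, and the currents with $i(\mu,\mu)=0$ are the measured laminations. If $S$ has cusps, all this holds for currents supported over a fixed compact part of $S$.

A \emph{box} is the set of geodesics joining two arcs of the circle at infinity. For closed $S$, the \emph{Liouville current} $\lambda_X$ gives the box $[x,x']\times[y,y']$, where $x,x',y,y'$ are in cyclic order, the mass
\[
\log\frac{|x-y|\,|x'-y'|}{|x'-y|\,|x-y'|}.
\]
It satisfies $i(\lambda_X,\mu)=\ell_X(\mu)$ and $i(\lambda_X,\lambda_X)=\pi^2|\chi|$.

Fix a pants decomposition with cuffs $\alpha_1,\dots,\alpha_D$. The lifts of the cuffs will be called \emph{walls}. They cut $\mathbb H^2$ into \emph{chambers}. Choose a wall over $\alpha_j$ and move it to the imaginary axis, so that its stabilizer is generated by $z\mapsto\rho z$ with $\rho>1$. A \emph{cut} is a pair $\xi<0<\eta$ of endpoints of walls of the two adjacent chambers. To a cut we attach the boxes
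\[
B^+=[-\infty,\xi]\times[0,\eta],\qquad B^-=(\xi,0)\times(\eta,\infty).
\]
Fix one cut for each $j$, and define the \emph{coordinates} of a current $\mu$ by
\[
m_j(\mu)=i(\mu,\alpha_j),\qquad \tau_j(\mu)=\mu(B^+)-\mu(B^-).
\]

The lifts of a multicurve $\gamma$ which cross the chosen wall form $m_j(\gamma)$ orbits under its stabilizer, counted with multiplicity. We call these orbits \emph{strands}. If a lift joins $(\rho^{i+1}\xi,\rho^i\xi)$ to $(\rho^{i'}\eta,\rho^{i'+1}\eta)$, its strand has \emph{winding number} $w=i-i'$. The strand then has $\max(w,0)$ members in $B^+$ and $\max(-w,0)$ in $B^-$. The wall itself lies in $B^+$. So, if $z_j$ is the coefficient of $\alpha_j$ in $\gamma$, then
\begin{equation}
\label{twisteq}
\tau_j(\gamma)=z_j+\sum_{\text{strands}}w.
\end{equation}

Call $(m,\tau)\in\integers^{2D}$ \emph{admissible} if all $m_j\geq0$, if $\tau_j\geq0$ whenever $m_j=0$, and if the $m_j$ at the three ends of each pair of pants have even sum (a cusp contributes $0$). The coordinates of a multicurve are admissible.

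\begin{theorem}
\label{main}
For every admissible $(m,\tau)$ and every $k\geq0$, there are exactly $p_S(k)$ multicurves with coordinates $(m,\tau)$ and $k$ crossings.
\end{theorem}

The applications will need some properties of the coordinates.

\begin{lemma}
\label{coordlem}
\begin{enumerate}
\item For every current, $m_j+|\tau_j|\leq C\ell$, where $C$ depends only on $X$ and the choices above.
\item The Dehn twist about $\alpha_j$ changes $\tau_j(\gamma)$ by $\pm m_j(\gamma)$ and preserves the other coordinates of $\gamma$.
\item The function $\tau_j$ is continuous at every current with no atom on $\alpha_j$.
\item If $S$ is closed, then $X\mapsto(m,\tau)(\lambda_X)$ is a homeomorphism from $\teich(S)$ to $(0,\infty)^D\times\reals^D$ which takes Weil--Petersson volume to Lebesgue measure.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the coordinates are given by masses of fixed relatively compact sets of geodesics. For (2), the winding number of a lift depends only on the walls it crosses just before and just after the chosen one. The twist slides the chambers on the two sides of each wall over $\alpha_j$ by one period, and does not slide along other walls.

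For (3), Poincar\'e recurrence shows that the geodesics asymptotic to a wall, other than the wall itself, have measure zero. The only wall in the closure of $B^\pm$ is the chosen one. So these boxes have null boundary.

For (4), we have $m_j(\lambda_X)=\ell_X(\alpha_j)$ and $\tau_j(\lambda_X)=\log(\eta/|\xi|)$. The latter is the signed distance between the projections of $\xi$ and $\eta$ to the wall. Up to sign, it is the Fenchel--Nielsen twist plus a function of the cuff lengths. By Wolpert \cite{wolpert}, the Weil--Petersson form is $\sum d\ell_j\wedge d\tau_j$ in Fenchel--Nielsen coordinates; this also fixes our normalization.
\end{proof}

\section{Permutations and planar trees}
\label{treesec}

\subsection{Matrices with given margins}
Let $M=(m_{ij})$ be a matrix of nonnegative integers. Its row sums $r_i$ and column sums $s_j$ are its \emph{margins}. Put
\[
\inv M=\sum_{i<i',\ j>j'}m_{ij}m_{i'j'},\qquad
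W(M)=q^{\inv M}\,\frac{\prod_i(q)_{r_i}\prod_j(q)_{s_j}}{\prod_{i,j}(q)_{m_{ij}}}.
\]
We also need \emph{periodic} matrices. These are indexed by $\integers^2$ and are invariant under a given translation of $\integers^2$ with positive coordinates. For them, the sum defining $\inv M$ and the three products are taken modulo the translation. The \emph{flux} of a periodic matrix is $\sum_{i\geq0>j}m_{ij}-\sum_{i<0\leq j}m_{ij}$.

\begin{lemma}
\label{matrixlem}
\begin{enumerate}
\item The sum of $W(M)$ over the finite matrices with given margins, of total $n$, is $(q)_n$.
\item The sum of $W(M)$ over the periodic matrices with given flux and given margins, of total $n>0$ per period, is $1-q^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $[n]!=(q)_n/(1-q)^n$, the generating function for permutations of $n$ letters by inversions. Divide the domain of a permutation into consecutive blocks of sizes $r_i$, and its range into blocks of sizes $s_j$. Let $m_{ij}$ count the points sent from block $i$ to block $j$. Given $M$, the permutation is specified by three independent choices:
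\begin{itemize}
\item for each block of the domain, the word listing the blocks its points go to;
\item for each block of the range, the word listing the blocks its points come from;
\item for each $(i,j)$, a permutation of $m_{ij}$ letters.
\end{itemize}
Its number of inversions is $\inv M$ plus the number of inversions of all these words and permutations. Words are counted by $q$-multinomial coefficients. So the permutations with matrix $M$ have generating function
\[
q^{\inv M}\prod_i\frac{[r_i]!}{\prod_j[m_{ij}]!}\ \prod_j\frac{[s_j]!}{\prod_i[m_{ij}]!}\ \prod_{i,j}[m_{ij}]!=\frac{W(M)}{(1-q)^n}.
\]
This proves (1).

For (2), apply the same argument to the bijections of $\integers$ which commute with translation by $n$, counting inversions modulo that translation. Composing with a shift changes the flux and preserves inversions, so we may assume that the flux is zero. These bijections form the affine symmetric group, and the number of inversions is the Coxeter length. By Bott's formula its generating function is $(1-q^n)/(1-q)^n$; see \cite[\S7.1 and \S8.3]{bb}.
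\end{proof}

Letting one diagonal entry tend to infinity, we see that (1) also holds for $2\times2$ matrices with one infinite diagonal entry. Letting both tend to infinity gives the Durfee rectangle identity
\begin{equation}
\label{durfee}
\sum_{b-c=\sigma}\frac{q^{bc}}{(q)_b(q)_c}=\frac1{(q)_\infty}\qquad(\sigma\in\integers).
\end{equation}

\subsection{Lines in a tree}
Let a group act on a planar tree, preserving the cyclic order at the vertices. A \emph{path} is a finite, unoriented, reduced edge path, and $|P|$ is the number of edges of $P$. A \emph{line} is a bi-infinite one. Two lines \emph{cross} if their four ends are distinct and linked. We assume that paths with at least two edges have trivial stabilizers.

A \emph{system of depth $j$} assigns a nonnegative integer $n_P$ to each path with $2\leq|P|\leq j$. We require that $n_P$ be invariant under the group, and nonzero on only finitely many orbits of each length. For $|P|<j$ we also require that $n_P$ be the sum of the values on the extensions of $P$ by one edge, at either given end. Systems of infinite depth correspond to invariant multisets of lines, with $n_P$ the number of lines containing $P$.

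The values on the extensions of $P$ by one edge at \emph{both} ends form a matrix $M_P$. We order its rows and its columns from left to right as seen along $P$, and omit those which are zero. Then $\inv M_P$ counts the crossing pairs of lines whose intersection is exactly $P$. Let $I(n)$ be the sum of $\inv M_P$ over the orbits of those paths $P$, single edges included, for which the system $n$ defines $M_P$. Finally, put
\[
F_j=\prod_{|P|=j}(q)_{n_P},\qquad Z_j=F_j/F_{j+1},
\]
the product being over orbits.

\begin{lemma}
\label{treelem}
Let $n$ be a system of depth $j+1\geq3$. Suppose that, for each $k$, only finitely many extensions $n'$ of $n$ to infinite depth have $I(n')\leq k$. Suppose also that for each of these, $Z_h(n')$ has a constant value $Z_\infty(n')$ for large $h$. Then
\[
Z_j(n)=\sum_{I(n')<\infty}q^{I(n')-I(n)}Z_\infty(n').
\]
\end{lemma}

\begin{proof}
A path with $j+2$ edges has a unique central subpath with $j$ edges. So extending $n$ to depth $j+2$ amounts to choosing, independently for each orbit of paths $P$ with $j$ edges, a matrix $M_P$ with prescribed margins. Each orbit of paths with $j+1$ edges occurs exactly twice as a margin. Multiplying the identities of Lemma \ref{matrixlem}(1) gives
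\[
F_j=\sum_{n'} q^{I(n')-I(n)}\,\frac{F_{j+1}^2}{F_{j+2}(n')},
\]
the sum being over the extensions to depth $j+2$. Divide by $F_{j+1}$ and iterate. For each $h\geq j$ we get $Z_j(n)=\sum q^{I(n')-I(n)}Z_h(n')$, summed over the extensions to depth $h+1$.

Any margins are those of a matrix without inversions. So every system extends to infinite depth with no increase in $I$. Fix $k$. For large $h$, truncation is therefore a bijection, preserving $I$, from the infinite extensions with $I\leq k$ to the extensions of depth $h+1$ with $I\leq k$. Now compare coefficients.
\end{proof}

The proof is unchanged if some of the $M_P$ with $|P|\geq2$ are $2\times2$ matrices with one infinite diagonal entry.

\section{Pairs of pants}
\label{pantssec}

Let $\Pi$ be one of our pairs of pants, and $\widetilde\Pi$ a chamber covering it. An \emph{arc} is a $\pi_1(\Pi)$-orbit of unordered pairs of distinct walls of $\widetilde\Pi$. A \emph{pattern} is a finite multiset of arcs and of closed geodesics in the interior of $\Pi$. A multicurve on $S$ induces a pattern on $\Pi$.

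Cut the interior of $\Pi$ into two ideal triangles along three \emph{leaves}. Each leaf joins two different ends of $\Pi$, spiraling onto a cuff or running out a cusp. The tree dual to the lifted leaves is trivalent and planar, and $\pi_1(\Pi)$ acts freely on it, with three orbits of edges. A line which always turns the same way is \emph{peripheral}, and so are its subpaths. There is one orbit of peripheral lines for each end of $\Pi$, and each has period two. We orient them so that they turn left.

Closed geodesics in the interior of $\Pi$ correspond to the periodic lines which are not peripheral. A geodesic which leaves $\widetilde\Pi$ through a wall eventually follows the peripheral line of that wall. We choose the sense of spiraling so that it does so in the forward direction. Arcs are thus represented by lines as well. We define the crossing number $\iota$ of a pattern to be the number of orbits of crossing pairs of its lines, with multiplicity. Note that two lines which leave through the same wall share an end, and so do not cross.

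\begin{theorem}
\label{pantsthm}
Let $m_1,m_2,m_3\geq0$ have even sum, with $m_i=0$ if the $i$-th end of $\Pi$ is a cusp. Consider the patterns with $m_i$ ends of arcs at the $i$-th end of $\Pi$. Only finitely many of them have a given crossing number, and
\[
\sum_{\text{patterns}}\ \frac{q^{\iota}}{\prod_{A}(q)_{n_A}}=\frac1{(q)_\infty^3},
\]
where $n_A$ is the multiplicity of the arc $A$.
\end{theorem}

A \emph{run} of a line is a maximal peripheral segment of it with at least two edges. It may be finite or a ray.

\begin{lemma}
\label{runlem}
If a pattern has $s$ orbits of finite runs of length at least $h$ around one end of $\Pi$, counted with multiplicity, then $\iota\geq s^2(h/2-2)$.
\end{lemma}

\begin{proof}
All branches leave a peripheral line on the same side. So two lines with runs $[x,x']$ and $[y,y']$ along it cross if $x<y<x'<y'$. Given an ordered pair of the $s$ orbits, possibly equal, fix a run $[x,x']$ from the first. At least $h/2-2$ translates of a run from the second have $x'-h<y\leq x'-2$. These crossings are all inequivalent, since the two lines meet in a peripheral path with at least two edges, which determines the two runs.
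\end{proof}

\begin{proof}[Proof of Theorem \ref{pantsthm}]
We use systems in which $n_P$ is declared to be $\infty$ for peripheral $P$, and is finite for all other $P$. In infinite depth these correspond to multisets of non-peripheral lines. For a peripheral $P$ with $|P|\geq2$, the matrix $M_P$ has one infinite entry, on the diagonal. For an edge $e$, both diagonal entries of $M_e$ are infinite. Its other entries $b_e$ and $c_e$ count the lines turning right then left, and left then right, at the two ends of $e$. This does not depend on the direction of travel.

Let $e_i$ be the edge orbit which is absent from the $i$-th peripheral line, and put $\sigma_i=b_{e_i}-c_{e_i}$. A run begins with a right-left turn and ends with a left-right turn. So the number of orbits of rays which follow the first peripheral line forwards, less the number which follow it backwards, is $\sigma_2+\sigma_3$. Our patterns therefore satisfy
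\begin{equation}
\label{sheareq}
\sigma_2+\sigma_3=m_1,\qquad\sigma_3+\sigma_1=m_2,\qquad\sigma_1+\sigma_2=m_3.
\end{equation}
These equations have a unique solution, which is integral.

Conversely, take a system of infinite depth with $I<\infty$ which satisfies \eqref{sheareq}. Lines which meet in a trivalent tree share an edge, so $I$ counts all crossings. There are only finitely many changes between left and right turns modulo the group. So there are finitely many orbits of lines, and each line is either periodic or eventually peripheral at both ends. If two rays followed the same peripheral line in opposite directions, their translates would give infinitely many crossings. By \eqref{sheareq}, there are thus exactly $m_i$ orbits of rays at the $i$-th end, all going forwards. So the system is one of our patterns.

Suppose that $\iota\leq k$. Then $b_ec_e\leq k$ and $b_e-c_e$ is fixed, which bounds the number of runs. Lemma \ref{runlem} bounds the lengths of the finite runs. This proves the finiteness assertion.

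Next we compute $Z_h$ for a fixed pattern and large $h$. Choose $h_0$ greater than the length of every finite run. The paths with $h$ edges and $n_P\neq0$ are of four kinds.
\begin{itemize}
\item Peripheral paths contribute $(q)_\infty^6$ to $F_h$.
\item Subpaths of periodic lines lie in no other line of the pattern. Their contribution is independent of $h$.
\item Some non-peripheral subpaths of arcs have a peripheral tail of length at least $h_0$ at exactly one end. The extension at that end is forced. It gives a bijection with the paths of the same kind and length $h+1$, preserving $n_P$.
\item The remaining subpaths of arcs have such a tail at both ends. Each determines its arc $A$, and has $n_P=n_A$. For each $A$, their number grows by one when $h$ does.
\end{itemize}
Hence $Z_\infty=1/\prod_A(q)_{n_A}$.

A system of depth $3$ has $I=\sum_eb_ec_e$ and $Z_2=1/\prod_e(q)_{b_e}(q)_{c_e}$. By Lemma \ref{treelem} and \eqref{durfee}, the sum in the theorem is
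\[
\prod_{i=1}^3\ \sum_{b-c=\sigma_i}\frac{q^{bc}}{(q)_b(q)_c}=\frac1{(q)_\infty^3}.\qedhere
\]
\end{proof}

\section{Gluing}
\label{gluesec}

\begin{proof}[Proof of Theorem \ref{main}]
Fix a pattern on each pair of pants, with the numbers of ends prescribed by $m$. Fix also the coefficients $z_j$ of the cuffs, with $z_j=\tau_j$ if $m_j=0$. We count the multicurves with these data and with twists $\tau$.

This time we use the \emph{tree of chambers}, whose vertices are the chambers and whose edges are the walls. A path with at least two edges has trivial stabilizer, since no nontrivial element preserves two different walls, and $\pi_1(S)$ is torsion free. The components of a multicurve which cross cuffs lift to periodic lines in this tree, and so define a system. Its values on paths with two edges are the multiplicities $n_A$ of the arcs.

Conversely, take a system of infinite depth with these values. It has $\sum m_j$ orbits of pairs consisting of a line and a two-edge subpath, counted with multiplicity. So its lines are periodic, of period at most $\sum m_j$, and come from closed geodesics. In particular, a system of depth $3$ has finitely many infinite extensions. For each of them, a long path lies in at most one of the distinct lines. So $F_h$ is eventually constant, and $Z_\infty=1$.

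Crossings are of three kinds. There are $\sum z_jm_j$ which involve a cuff. Those between lifts which cross no common wall are the crossings of the patterns. Those between lifts which do cross a common wall are counted by $I$.

A system of depth $3$ is a choice of a periodic matrix $M_j$, with given margins, for each cuff with $m_j>0$. Number the rows and columns starting from the chosen cut. By \eqref{twisteq}, the condition on the twist is then that $M_j$ have flux $\tau_j-z_j$. Each arc occurs twice as a margin. Lemmas \ref{treelem} and \ref{matrixlem}(2) now give
\begin{equation}
\label{glueeq}
\sum_{\text{infinite depth}}q^I=\sum_{\text{depth }3}q^I\,\frac{F_2}{F_3}
=\frac1{F_2}\prod_{m_j>0}\ \sum_{M_j}W(M_j)
=\frac{\prod_{m_j>0}(1-q^{m_j})}{\prod_A(q)_{n_A}}.
\end{equation}
When $m_j>0$, summing $q^{z_jm_j}$ over $z_j\geq0$ cancels the factor $1-q^{m_j}$. It remains to sum over the patterns. By Theorem \ref{pantsthm}, each of the $|\chi|$ pairs of pants contributes $(q)_\infty^{-3}$.
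\end{proof}

\begin{remark}
On the punctured torus, take $m=1$ and any $\tau$. There should be three multicurves with one crossing. One is the union of the cuff and a simple geodesic meeting it once. The other two are closed geodesics with a loop around the cusp, of the kind studied in \cite{rivin}.
\end{remark}

\section{Counting by length}

Theorem \ref{main} and Lemma \ref{coordlem}(1) give at once a bound which is uniform in $k$.

\begin{corollary}
\label{uniformcor}
There is a constant $C=C(X)$ such that $N_k(L)\leq C\,p_S(k)L^{2D}$ for all $k\geq0$ and $L\geq1$.
\end{corollary}

\begin{theorem}
\label{lengththm}
There is a constant $B(X)>0$ such that, for every $k\geq0$,
\[
N_k(L)\sim p_S(k)\,B(X)\,L^{2D}\qquad(L\to\infty).
\]
\end{theorem}

\begin{proof}
If $D=0$ this is Theorem \ref{main}. Otherwise fix $x\in(0,\infty)^D\times\reals^D$, and let $\gamma_L$ have $k$ crossings and coordinates $Lx+O(1)$.

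By Theorem \ref{pantsthm}, the arcs and closed geodesics in the patterns of $\gamma_L$ come from a finite list. There are $O(L)$ arcs. There are at most $k$ closed geodesics, since none is simple. Also $z_j\leq k$. Two strands with winding numbers $w$ and $w'$ cross at least $|w-w'|-1$ times, so by \eqref{twisteq} all winding numbers are bounded. It follows that the $\gamma_L$ stay in a compact part of $S$ and have length $O(L)$.

Every limit point of $\gamma_L/L$ is a measured lamination which crosses all the cuffs, and so has no atom on them. By Lemma \ref{coordlem}(3), its coordinates are $x$. There is only one such lamination $\mu_x$: the $m_j$ determine it in each pair of pants, and the $\tau_j$ determine the gluings (see \cite{ph}). Hence $\ell(\gamma_L)/L\to\ell(\mu_x)$. The limit is a positive homogeneous function of $x$, and does not depend on $k$.

Write $N_k(L)/L^{2D}$ as a Riemann sum over admissible vectors divided by $L$. The summand is at most $p_S(k)$. It vanishes outside a fixed ball, by Lemma \ref{coordlem}(1). By Theorem \ref{main}, it converges almost everywhere to $p_S(k)$ times the indicator function of $\{x:\ell(\mu_x)\leq1\}$. Dominated convergence completes the proof.
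\end{proof}

Taking $k=0$ shows that $B(X)$ is the Thurston volume of the set of measured laminations of length at most one.

\section{Counting curve types}
\label{typesec}

From now on $S$ is closed, of genus $g$. We put
\[
\beta(k)=\pi\sqrt{2|\chi|k}=2\pi\sqrt{(g-1)k}.
\]
With $E=3|\chi|$, the Hardy--Ramanujan formula for colored partitions \cite{meinardus} reads
\begin{equation}
\label{hr}
p_S(k)\sim\frac1{\sqrt2}\left(\frac E{24}\right)^{(E+1)/4}k^{-(E+3)/4}\,e^{\beta(k)}.
\end{equation}

A current $\mu$ is \emph{filling} if $i(\mu,\mu')>0$ for all $\mu'\neq0$. The filling currents form an open set $\mathcal F$, which contains the Liouville currents. The group $\mcg(S)$ acts properly on $\mathcal F$, because $i(\mu,\cdot)$ is uniformly comparable to $\ell_X$ as $\mu$ ranges over a compact subset of $\mathcal F$.

Choose one pants decomposition from each of the finitely many $\mcg(S)$-orbits. Call a multicurve with $k$ crossings \emph{reduced} if, for one of these decompositions,
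\[
0\leq\tau_j\leq m_j\leq C_0\sqrt k\quad\text{for all }j.
\]
By Theorem \ref{main}, there are $O(k^Dp_S(k))$ reduced multicurves with $k$ crossings. The next lemma is a variant of a theorem of Aougab, Gaster, Patel and Sapir \cite{agps}.

\begin{lemma}
\label{berslem}
If $C_0=C_0(g)$ is large enough, then every multicurve all of whose components take part in a crossing has the type of a reduced one.
\end{lemma}

\begin{proof}
Draw $\gamma$ with $k$ double points, using parallel copies for multiple components. Give a regular neighborhood the flat structure made of $k$ crosses, each consisting of five unit squares, glued end to end. Extend its conformal structure to $S$, and let $Y=\varphi|dz|$ be the conformal hyperbolic metric. The components are the cores of immersed flat annuli of width one. These annuli have total area $6k$, and cover no point more than twice. Integrating over them, we get by Cauchy--Schwarz
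\[
\ell_Y(\gamma)\leq\iint\varphi\leq\sqrt{6k\cdot2\cdot2\pi|\chi|}.
\]
By Bers' theorem and the collar lemma \cite{buser}, $Y$ has a pants decomposition whose cuffs have collars of width bounded below in terms of $g$. So each cuff meets $\gamma$ at most $C_0\sqrt k$ times. Move this decomposition to one of the chosen ones, and apply Lemma \ref{coordlem}(2). If $m_j=0$, then $\alpha_j$ is not a component, and $\tau_j=0$.
\end{proof}

\begin{theorem}
\label{typethm}
The number $\mathcal O(k)$ of types of closed geodesics with at most $k$ self-intersections satisfies $\log\mathcal O(k)\sim\beta(k)$.

Moreover, let $G(L,k)$ be the number of closed geodesics on $X$ with length at most $L$ and at most $k$ self-intersections. As $L$ and $k$ tend to infinity independently,
\[
(1-o(1))\min\{L,\beta(k)\}\leq\log G(L,k)\leq\min\{L,\beta(k)\}+O(\log L).
\]
\end{theorem}

\begin{proof}
The upper bound for $\mathcal O(k)$ follows from Lemma \ref{berslem} and \eqref{hr}. The upper bound for $G(L,k)$ follows from Corollary \ref{uniformcor}, \eqref{hr}, and the prime geodesic theorem.

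The lower bounds come from the behavior of a typical geodesic, as in \cite{lalley,as}. There are $e^{(1+o(1))R}$ closed geodesics of length at most $R$. By Bowen's equidistribution theorem \cite{bowen} and the ergodicity of the geodesic flow, a proportion tending to one of them have $\gamma/\ell(\gamma)$ in any given neighborhood of $\lambda_X/(\pi^2|\chi|)$. By continuity of $i$, almost all of them satisfy
\[
\iota(\gamma)\leq(1+o(1))\frac{R^2}{2\pi^2|\chi|}.
\]
This is at most $k$ if $R\leq(1-\epsilon)\beta(k)$ and $R$ is large, which gives the lower bound for $G$. Since the action on $\mathcal F$ is proper, only boundedly many of these geodesics have any one type. This gives the lower bound for $\mathcal O(k)$.
\end{proof}

\section{Random curves and hyperbolic metrics}
\label{limitsec}

Define $t=t(k)>0$ by $2k=\pi^2|\chi|t^2$. If $\gamma$ has $k$ crossings, then $\gamma/t$ has the same self-intersection number as a Liouville current.

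\begin{theorem}
\label{limitthm}
Let $X\in\teich(S)$. Let $x_k$ be admissible vectors such that $x_k/t$ tends to the coordinates of $\lambda_X$ as $k\to\infty$. Choose $\gamma_k$ uniformly among the $p_S(k)$ multicurves with coordinates $x_k$ and $k$ crossings. Then $\gamma_k/t\to\lambda_X$ in probability.
\end{theorem}

The link between crossings and hyperbolic geometry is the relation
\begin{equation}
\label{relation}
e^{-b-c}(1-e^{-a})(1-e^{-d})=(1-e^{-b})(1-e^{-c})
\end{equation}
for a table $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of nonnegative numbers, where $a$ and $d$ may be infinite. Along a family of tables $(a-x,b+x,c+x,d-x)$, the left side does not increase and the right side strictly increases. So a solution is determined by its margins, or by $b-c$ if $a=d=\infty$.

\begin{lemma}
\label{ptolemy}
Divide each of the two arcs of a box in two. The Liouville masses of the four resulting boxes satisfy \eqref{relation}, where $b$ and $c$ belong to the two boxes whose geodesics always cross.
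\end{lemma}

\begin{proof}
Let $x_0,x_1,x_2,y_2,y_1,y_0$ be the endpoints, in cyclic order. Put $\delta_{ij}=|x_i-y_j|$, $f_i=|x_i-x_{i-1}|$ and $g_j=|y_j-y_{j-1}|$. Ptolemy's theorem gives
\[
1-e^{-a}=\frac{f_1g_1}{\delta_{01}\delta_{10}},\quad
1-e^{-d}=\frac{f_2g_2}{\delta_{12}\delta_{21}},\quad
e^b-1=\frac{f_1g_2}{\delta_{01}\delta_{12}},\quad
e^c-1=\frac{f_2g_1}{\delta_{10}\delta_{21}}.
\]
The product of the first two equals the product of the last two.
\end{proof}

To a multicurve we attach the following countable list of tables.
\begin{enumerate}
\item[(i)] The matrices $M_P$ for paths in the trivalent trees of Section \ref{pantssec}.
\item[(ii)] For a path $P$ in the tree of chambers with $|P|\geq2$, the tables obtained from $M_P$ by merging the rows into two consecutive groups, and likewise the columns. The groups are separated at endpoints of walls.
\item[(iii)] For each cuff, each cut and each $w\in\integers$, the table with $a=d=u_w$, $b=u_{w-1}$ and $c=u_{w+1}$. Here $u_w$ is the number of strands with winding number $w$ relative to the cut.
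\end{enumerate}

\begin{lemma}
\label{conclem}
Each table of $\gamma_k$ on this list, divided by $t$, satisfies \eqref{relation} up to an error $O(t^{-1/3})$, with probability tending to one.
\end{lemma}

\begin{proof}
Put $q=e^{-1/t}$, and give each multicurve with coordinates $x_k$ the probability $q^{\iota}(q)_\infty^{E}$. Conditioning on $\iota=k$ gives the law of $\gamma_k$. Since $(q)_\infty\geq e^{-\pi^2t/6}$, formula \eqref{hr} shows that this event has probability at least $t^{-O(1)}$. So it is enough to show that, before conditioning, the probability of failure is smaller than every power of $t$.

Reveal the multicurve in the order in which we counted it: first the patterns, depth by depth, then the $z_j$, and then the system in the tree of chambers, depth by depth. Lemma \ref{treelem} and \eqref{glueeq} give the total weight of the completions at each stage. They show that the conditional law of each new matrix $M$ is proportional to $W(M)$. By the proof of Lemma \ref{matrixlem}, $M$ is distributed as the matrix of a permutation weighted by $q^{\inv}$. So the law keeps its form when consecutive rows or columns are merged.

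For a table of kind (i) or (ii), condition on the family $(a-x,b+x,c+x,d-x)$ in which it lies. Its law is then proportional to $q^{bc}/\bigl((q)_a(q)_b(q)_c(q)_d\bigr)$. The ratio of consecutive probabilities is
\begin{equation}
\label{ratio}
\frac{q^{b+c+1}(1-q^a)(1-q^d)}{(1-q^{b+1})(1-q^{c+1})}.
\end{equation}

For kind (iii), merge the rows and columns between consecutive translates of the cut. The merged matrix has entries $u_{i-j}$, and its number of inversions is
\begin{equation}
\label{toeplitz}
\sum_{w<w'}(w'-w-1)u_wu_{w'}.
\end{equation}
Condition on the family obtained by adding multiples of $(1,-2,1)$ to $(u_{w-1},u_w,u_{w+1})$. Along it, \eqref{toeplitz} equals $u_{w-1}u_{w+1}$ plus a constant. So the ratio is again \eqref{ratio}, with $a-1$ in place of $d$.

In each case the ratio is multiplied by at most $q^2$ at every step. So the probability of being more than $t^{2/3}$ steps from the most likely table is $O(t\exp(-t^{1/3}))$. One step changes $q^a,q^b,q^c,q^d$ by $O(1/t)$. At the most likely table the ratio is at most $1$, and either the preceding ratio is at least $1$ or $bc=0$. So \eqref{relation} holds there up to $O(1/t)$, and the lemma follows.
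\end{proof}

\begin{proof}[Proof of Theorem \ref{limitthm}]
By Lemma \ref{conclem} and a diagonal argument, we may assume that $\gamma_k$ is a fixed sequence along which every table on the list, divided by $t$, satisfies \eqref{relation} in the limit. It suffices to show that every subsequence has a further subsequence converging to $\lambda_X$.

For a path $P$ in any of our trees, the geodesics crossing all the leaves or walls of $P$ form a box. We write $\lambda_X(P)$ for its mass. Almost every geodesic for $\lambda_X$ crosses infinitely many walls in both directions, so these masses obey the same consistency conditions as the $n_P$.

\emph{Step 1: paths in a pair of pants.} The count which gave \eqref{sheareq} applies to $\lambda_X$ too. So for each edge $e$, the numbers $(b_e-c_e)/t$ tend to the corresponding difference for $\lambda_X$. Also $b_ec_e\leq k=O(t^2)$. Lemma \ref{ptolemy}, uniqueness of solutions of \eqref{relation}, and induction on $|P|$ now give $n_P/t\to\lambda_X(P)$ for every non-peripheral $P$.

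\emph{Step 2: arcs.} Represent an arc $A$ by a line. Let $P_h$ be the subpath which contains all its finite runs and the first $h$ edges of both its infinite runs. Any other line containing $P_h$ has a finite run of length at least $h$, starting where one of these infinite runs starts. By Lemma \ref{runlem}, $0\leq n_{P_h}-n_A=O(t/\sqrt h)$. As $h\to\infty$, $\lambda_X(P_h)$ tends to the mass $\lambda_X(A)$ of the geodesics crossing both walls of $A$. Hence $n_A/t\to\lambda_X(A)$.

\emph{Step 3: crossing a cuff.} Consider the periodic matrix $M_j$ at $\alpha_j$, with rows and columns now indexed by all the other walls of the two adjacent chambers. Pass to a subsequence along which $M_j/t$ converges entrywise, to $\nu$ say.

We check that no mass is lost. By Step 2 the margins converge to those of $\lambda_X$, whose sum over a period is $\ell_X(\alpha_j)=\lim m_j/t$. Since $z_j\leq k/m_j=O(t)$, the mean winding number is bounded, by \eqref{twisteq}. The sum \eqref{toeplitz} is at most $k$, so $\sum|w|u_w=O(t)$. Thus all but an arbitrarily small proportion of the strands lie in a fixed finite set of orbits of entries. It follows that $\nu$ has the same margins as $\lambda_X$. Also, for every cut, $u_w/t$ tends to the corresponding mass $v_w$ of $\nu$, and $\sum|w|v_w<\infty$.

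The tables of kind (iii) give
\[
(1-e^{-v_w})^2=(e^{v_{w-1}}-1)(e^{v_{w+1}}-1).
\]
If one $v_w$ vanished then all would, so all are positive. Choose $y_w>0$ with $e^{v_w}=y_{w-1}y_{w+1}/y_w^2$, and put $\Delta_w=y_{w-1}y_{w+1}-y_w^2>0$. The relation becomes $\Delta_w^2=\Delta_{w-1}\Delta_{w+1}$. After multiplying $y_w$ by a geometric progression, we may assume that $\Delta_w$ is constant. Then $(y_{w-1}+y_{w+1})/y_w$ is a constant greater than $2$, and $y_w$ is a multiple of $\cosh\frac12(wl-\theta)$ for some $l>0$ and $\theta$. Summation by parts gives $l=\sum v_w$ and $\theta=\sum wv_w$. So the sequence $v_w$ is determined by its sum, which is $\ell_X(\alpha_j)$, and by the flux $\theta$ through the cut.

Let $X'$ be the metric which has the same cuff lengths as $X$, and whose twists $\tau_j$ are these fluxes through the chosen cuts. At each cuff, $\nu$ and $\lambda_{X'}$ have the same margins. The margins determine the difference between the fluxes through any two cuts. So $\nu$ and $\lambda_{X'}$ have the same flux through every cut. By Lemma \ref{ptolemy} they have the same $v_w$ for every cut, and so give the same mass $\sum\max(w,0)v_w$ to every box $B^+$. Each entry of the matrix is an alternating sum of four such masses. Hence $n_P/t\to\lambda_{X'}(P)$ for all paths with two or three edges in the tree of chambers.

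\emph{Step 4: longer paths.} Suppose that this convergence holds for paths with $h$ and $h+1$ edges, and let $|P|=h\geq2$. The margins of $M_P/t$ converge to those of $\lambda_{X'}$, and so does their total. So the margins of the tables of kind (ii) converge. By uniqueness in \eqref{relation}, so do the tables themselves, and hence the entries of $M_P/t$. By induction, $n_P/t\to\lambda_{X'}(P)$ whenever $|P|\geq2$.

\emph{Step 5: conclusion.} Almost every geodesic lies in boxes of paths which shrink to it. Two such boxes are disjoint or meet in a third. By inclusion and exclusion,
\[
\liminf\gamma_k(U)/t\geq\lambda_{X'}(U)
\]
for every open set $U$ of geodesics. By compactness of $S$, there is then an $\epsilon>0$ such that, for large $k$, every geodesic segment of length one crosses $\gamma_k$ at least $\epsilon t$ times. Since $i(\gamma_k,\gamma_k)=O(t^2)$, we get $\ell(\gamma_k)=O(t)$.

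So a subsequence of $\gamma_k/t$ converges, and the limit is $\lambda_{X'}+\mu$ for some current $\mu$. Its self-intersection number is
\[
\pi^2|\chi|=\pi^2|\chi|+2\ell_{X'}(\mu)+i(\mu,\mu).
\]
Hence $\mu=0$. Finally $X'=X$, by parts (3) and (4) of Lemma \ref{coordlem}.
\end{proof}

\section{The volume of moduli space}

Let $\mathcal M_g=\teich(S)/\mcg(S)$ carry the Weil--Petersson measure, of total mass $V_g$. We use the orbifold convention, which includes a factor $\frac12$ when $g=2$. Recall that
\[
T(k)=\sum_{[\gamma]}\frac1{|\stab\gamma|},
\]
the sum being over the types of filling multicurves with $k$ crossings.

\begin{theorem}
\label{wpthm}
As $k\to\infty$,
\[
T(k)\sim\frac{V_g}{2^{2g-3}}\left(\frac k{\pi^2(g-1)}\right)^{3g-3}p_S(k).
\]
Moreover, for every bounded continuous $\mcg(S)$-invariant function $\Phi$ on $\mathcal F$,
\[
\frac1{T(k)}\sum_{[\gamma]}\frac{\Phi(\gamma/t)}{|\stab\gamma|}\longrightarrow\frac1{V_g}\int_{\mathcal M_g}\Phi(\lambda_X)\,dX.
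\]
If $g\geq3$, both statements also hold without the weights.
\end{theorem}

\begin{proof}
The $2g-2$ parity conditions on $m$ satisfy exactly one relation modulo $2$, because $S$ is connected. So they define a sublattice of index $2^{2g-3}$.

Let $f$ be continuous with compact support in $\mathcal F$. The coordinates are bounded on its support. Group the multicurves by their coordinates, and apply Theorems \ref{main} and \ref{limitthm}, Lemma \ref{coordlem}(4), and dominated convergence. This gives
\begin{equation}
\label{vague}
\frac{2^{2g-3}}{t^{2D}p_S(k)}\sum_{\iota(\gamma)=k}f(\gamma/t)\longrightarrow\int_{\teich(S)}f(\lambda_X)\,dX.
\end{equation}
The action on $\mathcal F$ is proper. So every continuous invariant $\Phi$ with compact support modulo $\mcg(S)$ is the sum of the translates of such an $f$. For these $\Phi$, \eqref{vague} reads
\begin{equation}
\label{quotient}
\frac{2^{2g-3}}{t^{2D}p_S(k)}\sum_{[\gamma]}\frac{\Phi(\gamma/t)}{|\stab\gamma|}\longrightarrow\int_{\mathcal M_g}\Phi(\lambda_X)\,dX.
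\end{equation}

It remains to show that no mass escapes. By Lemma \ref{berslem}, every filling type has a reduced representative. By Theorem \ref{main}, for large $k$ only $O(\epsilon t^{2D}p_S(k))$ reduced multicurves have some $m_j<\epsilon t$. For the others, the coordinates divided by $t$ lie in a compact subset of $(0,\infty)^D\times\reals^D$. Theorem \ref{limitthm} holds along all convergent sequences, and hence uniformly on this set. So all but $o(t^{2D}p_S(k))$ of these multicurves have $\gamma/t$ in a fixed compact subset of $\mathcal F$. Since $\epsilon$ is arbitrary, \eqref{quotient} holds for all bounded continuous invariant $\Phi$. Taking $\Phi=1$, and recalling that $t^2=k/(\pi^2(g-1))$, we obtain both statements.

The estimate on escaping mass did not use the weights. The currents with nontrivial stabilizer form a closed subset of $\mathcal F$. If $g\geq3$, this set contains $\lambda_X$ for almost no $X$. By \eqref{vague}, the types with nontrivial stabilizer are then negligible.
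\end{proof}

By \eqref{hr}, $T(k)$ is asymptotic to an explicit constant times $k^{(6g-9)/4}e^{2\pi\sqrt{(g-1)k}}$. Our exact formula does not see the number of components, and for single curves Theorem \ref{typethm} gives only the exponential rate.

\begin{question}
Is the proportion of connected curves among the filling types with $k$ crossings asymptotic to a constant times $k^{-1/4}$? This is what one would guess by comparing geodesics and multicurves of length $\beta(k)$.
\end{question}

\end{document}
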